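\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sig}{\Sigma}\newcommand{\eps}{\varepsilon}\newcommand{\M}{\mathcal{M}}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Integer counts of curves of any genus on symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an integrality theorem of Gopakumar--Vafa type for the Gromov--Witten invariants of every closed symplectic four-manifold, in all genera and all classes. Their generating series is a product of universal factors, and the exponents are integer counts of immersed curves which extend Taubes' count of embedded ones. The proof has two steps: (1) the signs of all coverings below a given Galois covering of a rigid curve are read off from one real representation, (2) the orbit type strata of this representation supply integer weights. For the plane blown up at any number of very general points, we also show that Segre's conjectural inequality is equivalent to the absence of degenerate curves from the count, and that it makes all our integers nonnegative.
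\end{abstract}

\tableofcontents

\section{Introduction}

On a del Pezzo surface, the Gromov--Witten invariants of any genus are numbers of curves. They were computed by Caporaso and Harris \cite{CH} for the plane, by Vakil \cite{Va} in degree $\ge3$, by Shoval and Shustin \cite{SS} in degree $2$, and by Brugall\'e \cite{Br} in degree $1$. Parker \cite{Pa} computed the invariants of the plane $\PP^2_r$ blown up at any number $r$ of points. Beyond the del Pezzo range, however, the invariants need not be integers: fractions appear in genus one on $\PP^2_9$, and in arbitrarily high genus on $\PP^2_{11}$. One thus has to ask which integers they encode.

The question makes sense for every closed symplectic four-manifold. Taubes \cite{Ta} defined an integer count of \emph{embedded} curves, in which multiply covered tori receive special weights, and Ionel and Parker \cite{IP1} expressed it through Gromov--Witten invariants. That count does not include nodal curves or coverings of curves of genus $\ge2$. For the general case, Gerig and Wendl \cite{GW} proved that unbranched coverings are generically regular, and deduced that the denominator of an invariant is bounded in terms of the divisibility of its class. In dimension six, the corresponding question is answered by the Gopakumar--Vafa formula, proved by Ionel and Parker \cite{IP2}.

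Here we answer it in dimension four. Let $N_D$ be the Gromov--Witten invariant without insertions of a class $D$. Its genus is necessarily $g(D)=KD+1$. Theorem \ref{t1} states that
$$\exp\Big(\sum_DN_Dq^D\Big)=\prod_D\Big(\sum_\lambda h(\lambda)^{2g(D)-2}q^{|\lambda|D}\Big)^{n_D},\qquad n_D\in\Z,$$
where $\lambda$ runs over all partitions and $h(\lambda)$ is the product of the hook lengths. Moreover, $n_D$ is a finite sum of explicit integer weights of pseudoholomorphic curves in the class $D$. For tori, the weights reproduce Taubes' generating functions (Example \ref{ex1}).

Taubes found his weights by analyzing the bifurcations of covered tori. In higher genus every finite group occurs as a group of deck transformations, and we avoid bifurcation analysis altogether. We fix one almost complex structure and show that the signs of the coverings are the numbers of fixed points of a virtual finite set with a group action. The analytic input is the transversality theorem of \cite{GW,We}. The algebraic input is classical: it is the unit of the Burnside ring attached to a real representation \cite{tD}. Related work includes the bifurcation analysis of Bai and Swaminathan in dimension six \cite{BS}, and the integer invariants proposed by Fukaya and Ono \cite{FO} and constructed by Bai and Xu \cite{BX} through abstract perturbations.

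In Section \ref{sec3} we return to $\PP^2_r$. We do not prove that the $n_D$ count algebraic curves on a very general $\PP^2_r$, nor that they are nonnegative. Theorem \ref{t2} derives nonnegativity, and an interpretation by algebraic curves with multiplicities, from Segre's inequality, which remains open.

\section{Counting curves on a symplectic four-manifold}

\subsection{General setting}

{\bf Notation.} For $g\ge0$, put
$$P_g(t)=\sum_\lambda h(\lambda)^{2g-2}t^{|\lambda|},\qquad \log P_g(t)=\sum_{d\ge1}a_d(g)t^d,$$
the first sum including the empty partition. Then $P_0=e^t$, $P_1=\prod_k(1-t^k)^{-1}$, and $P_g\in1+t\Z[[t]]$ for all $g\ge1$.

\medskip\noindent
{\bf Coverings.} For a closed connected Riemann surface $C$ of genus $g$, let $\Cov(C)$ be the set of isomorphism classes of finite connected unbranched coverings $Y\to C$, including $C$ itself. We write $\Hom_C(Y,Z)$ for the set of maps over $C$, and $\Aut_CY$ for the deck group. By Frobenius' formula, $\pi_1(C)$ has $d!\sum_{|\lambda|=d}h(\lambda)^{2g-2}$ homomorphisms to $S_d$. Passing to connected coverings gives Mednykh's formula \cite{Me}
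\begin{equation}\label{emed}
\sum_{Y\in\Cov(C)}\frac{t^{\deg Y}}{|\Aut_CY|}=\log P_g(t).
\end{equation}

\medskip\noindent
{\bf Manifolds and invariants.} Let $(\Sig,\omega)$ be a closed symplectic four-manifold with canonical class $K$. Put
$$A=\{D\in H_2(\Sig,\Z)\ :\ \omega(D)>0,\ KD\ge-1\},\qquad g(D)=KD+1 .$$
For $D\in A$ and a compatible almost complex structure $J$, let $\M_D$ be the space of $J$-holomorphic stable maps of genus $g(D)$ and class $D$, with connected domain and no marked points. It is compact and has virtual dimension zero. Its virtual degree is $N_D\in\Q$.

The numbers $N_D$ are the only source of fractions among the primary invariants of nonzero classes. Indeed, an insertion of degree $\le1$ makes the invariant vanish, and insertions of degree $2$ are removed by the divisor axiom. An invariant with an integral insertion of degree $\ge3$ is a signed count of simple curves, hence an integer \cite{GW}.

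Generating series are taken in the Novikov ring, where finitely many classes are allowed below each bound on the area. The classes of $J$-curves satisfy this condition.

\subsection{Dimension count and generic elements}

A \emph{simple curve} is a somewhere injective $J$-holomorphic map $v:C\to\Sig$ from a closed connected Riemann surface. Its \emph{index} is $g(C)-1-K\cdot v_*[C]$, half the real Fredholm index.

\begin{proposition}\label{p1}
Suppose that all simple $J$-curves have nonnegative index. Then the elements of $\M_D$ are exactly the maps of class $D$ of the form
$$Y\longrightarrow C\overset{v}{\longrightarrow}\Sig,$$
where $v$ is simple of index zero and $Y\in\Cov(C)$. The map determines $v$ and $Y$ up to isomorphism, and its automorphism group is $\Aut_CY$.
\end{proposition}

{\bf Proof} (cf. \cite{GW}). Take an element of $\M_D$. Let the $i$-th component of its normalized domain have genus $g_i$, class $D_i$, and $k_i$ preimages of nodes. Then
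\begin{equation}\label{edim}
0=g(D)-1-KD=\sum_i\Big(g_i-1-KD_i+\frac{k_i}2\Big).
\end{equation}
The term of a contracted component is positive by stability. Any other component covers a simple curve of some index $\iota_i\ge0$, with degree $d_i$ and total ramification $b_i$. By the Riemann--Hurwitz formula, its term equals $d_i\iota_i+(b_i+k_i)/2\ge0$. Hence there are no contracted components, nodes or ramification points, and the underlying simple curve has index zero.

The same computation gives the converse. The last assertion follows from the uniqueness of the factorization through a simple curve. \proofend

We use the following theorem of Wendl \cite[Theorem B]{We}, which sharpens the main result of \cite{GW}:
\begin{quote}
\emph{For $J$ in a Baire set of compatible almost complex structures, all simple $J$-curves and all their unbranched coverings are Fredholm regular.}
\end{quote}
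Fix such a $J$ until the end of this section. Regular curves have nonnegative index, so Proposition \ref{p1} applies. Each $\M_D$ is compact and consists of regular curves of index zero. It is therefore finite, and
\begin{equation}\label{eN}
N_D=\sum_{(v,Y)\in\M_D}\frac{\eps(Y)}{|\Aut_CY|},
\end{equation}
where $\eps(Y)=\pm1$ is the orientation sign.

We recall the description of this sign (see \cite{Ta,IP1,GW}). A regular curve of index zero is an immersion, since a critical point would contribute to the kernel of the linearized equation. On its normal bundle, the linearization is an invertible real linear operator $\bar\partial+B$, where $\bar\partial$ is a complex linear Cauchy--Riemann operator and $B$ is antilinear of order zero. Consider the path
$$L_s=\bar\partial+sB,\qquad 0\le s\le1 .$$
The determinant line of $L_0$ has a complex orientation, which we transport along the path. Since $L_1$ is invertible, its determinant line is canonically trivial. The sign compares the transported orientation with the canonical one. The operators $L_s$ of a covering $Y$ are the pullbacks of those of $C$.

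\subsection{Signs of coverings}

Fix a simple curve $v:C\to\Sig$ of index zero.

\begin{proposition}\label{p2}
Let $\tilde C\in\Cov(C)$ be a Galois covering with group $G$. There is a finite-dimensional real representation $V$ of $G$ such that
$$\eps(\tilde C/H)=(-1)^{\dim V^H}\quad\text{for every subgroup }H\subset G .$$
\end{proposition}

{\bf Proof.} Let $\mathcal N$ be the normal bundle of $\tilde C\to\Sig$, and consider the $G$-equivariant Fredholm operators
$$L_s:\mathcal E=W^{1,2}(\mathcal N)\longrightarrow\mathcal F=L^2(\Lambda^{0,1}\otimes\mathcal N).$$
The group $G$ acts freely on $\tilde C$, so the operators of $\tilde C/H$ are the restrictions $L_s^H:\mathcal E^H\to\mathcal F^H$.

\smallskip
{\it Step 1: Reduction to finite dimension.} By compactness of $[0,1]$, there is a finite-dimensional subspace $F\subset\mathcal F$ with $L_s(\mathcal E)+F=\mathcal F$ for all $s$. Enlarging it, we may take $F$ complex and $G$-invariant. The spaces $U_s=L_s^{-1}(F)$ form a real $G$-vector bundle over $[0,1]$, and we have exact sequences
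\begin{equation}\label{eseq}
0\to\ker L_s\to U_s\overset{L_s}{\longrightarrow}F\to\operatorname{coker}L_s\to0 .
\end{equation}
They stay exact after taking $H$-invariants. Thus the determinant line of $L_s^H$ is identified, continuously in $s$, with $\det U_s^H\otimes(\det F^H)^*$. Choose an equivariant trivialization $\tau_s:U_0\to U_s$ with $\tau_0=\mathrm{id}$.

\smallskip
{\it Step 2: The complex end of the path.} For $s=0$, the sequence (\ref{eseq}) consists of complex representations. Hence $[U_0]-[F]$ is the equivariant index of $\bar\partial$. Its character vanishes at every element other than the identity, by the holomorphic Lefschetz formula for a free action. It also vanishes at the identity, by Riemann--Roch, because the index of $\tilde C$ is zero and so
$$\deg\mathcal N=-K\cdot[\tilde C]+2g(\tilde C)-2=g(\tilde C)-1 .$$
Therefore there is a complex linear $G$-isomorphism $a:F\to U_0$.

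\smallskip
{\it Step 3: Comparison of orientations.} For every $H$, the isomorphism $a:F^H\to U_0^H$ is complex linear, so it defines the complex orientation of the determinant line of $L_0^H$. The transported orientation at $s=1$ is defined by $\tau_1a:F^H\to U_1^H$. The canonical one is defined by $L_1^{-1}:F^H\to U_1^H$. Hence, for the real $G$-automorphism $\Phi=L_1\tau_1a$ of $F$,
$$\eps(\tilde C/H)=\operatorname{sign}\det\big(\Phi|_{F^H}\big).$$
Let $V\subset F$ be the sum of the generalized eigenspaces of $\Phi$ with negative real eigenvalues. It is $G$-invariant, and $V^H$ is the corresponding subspace for $\Phi|_{F^H}$. The other eigenvalues are positive or come in conjugate pairs, so the sign equals $(-1)^{\dim V^H}$. \proofend

\subsection{Weights}

\begin{definition}\label{d1}
The weights $w(Z)\in\Q$, $Z\in\Cov(C)$, are the solution of the system
\begin{equation}\label{ew}
\eps(Y)=\sum_{Z\in\Cov(C)}|\Hom_C(Y,Z)|\;w(Z),\qquad Y\in\Cov(C).
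\end{equation}
\end{definition}

The right-hand side equals $|\Aut_CY|\,w(Y)$ plus finitely many terms with $\deg Z<\deg Y$. So the solution exists and is unique. Moreover, $w(Y)$ is determined by the equations of the coverings dominated by $Y$. In particular, $w(C)=\eps(C)$.

Denote by $\chi_c$ the Euler characteristic with compact supports. It is additive on semialgebraic sets, and $\chi_c(\mathbb R^k)=(-1)^k$.

\begin{proposition}\label{p3}
All weights are integers. More precisely, in the notation of Proposition \ref{p2}, for a subgroup $I\subset G$ let $V_{(I)}$ be the set of vectors whose stabilizer is conjugate to $I$. Then
\begin{equation}\label{echi}
w(\tilde C/I)=\chi_c\big(V_{(I)}/G\big).
\end{equation}
\end{proposition}

{\bf Proof.} The sets $V_{(I)}$, taken over the conjugacy classes $(I)$ of subgroups, form a semialgebraic partition of $V$. For a subgroup $H$, every fibre of the semialgebraic map $V^H\cap V_{(I)}\to V_{(I)}/G$ is in bijection with $(G/I)^H$. Hence
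$$\eps(\tilde C/H)=(-1)^{\dim V^H}=\chi_c(V^H)=\sum_{(I)}\big|(G/I)^H\big|\;\chi_c\big(V_{(I)}/G\big).$$
The coverings dominated by $\tilde C$ are the $\tilde C/I$, one for each conjugacy class, and $|\Hom_C(\tilde C/H,\tilde C/I)|=|(G/I)^H|$. So the numbers $\chi_c(V_{(I)}/G)$ solve the equations (\ref{ew}) of these coverings, and uniqueness gives (\ref{echi}). Every covering is dominated by a Galois one. \proofend

\begin{example}\label{ex1}
\rm (1) Let $C$ be a torus with $\eps(C)=1$, and suppose that $k$ of its three double coverings have sign $-1$. In a two-dimensional irreducible real representation of an abelian group, all fixed subspaces have even dimension. So only the characters of order two affect the signs. The $k$ double coverings get weight $-1$, the covering with group $(\Z/2)^2$ gets the weight $w_4$ below, and all other nontrivial coverings get weight $0$:
\begin{center}
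\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l||c|c|c|c|}
\hline $k$&0&1&2&3\\
\hline $w_4$&0&0&1&1\\
\hline $\prod_Y(1-t^{\deg Y})^{-w(Y)}$&$\frac1{1-t}$&$1+t$&$\frac{1+t}{1+t^2}$&$\frac{(1+t)(1-t^2)}{1+t^2}$\\
\hline
\end{tabular}
\end{center}
The last row consists of Taubes' generating functions \cite{Ta}.

(2) In higher genus, non-Galois coverings may carry weight. If $G=S_3$ and $V$ is its reflection representation, then (\ref{echi}) gives the weights $1,0,-2,1$ to the coverings of degrees $1,2,3,6$.
\end{example}

\subsection{Product formula}

For $D\in A$, define the integer
\begin{equation}\label{en}
n_D=\sum_{(v,Y)\in\M_D}w(Y).
\end{equation}

\begin{theorem}\label{t1}
For every closed symplectic four-manifold,
\begin{equation}\label{emain}
\exp\Big(\sum_{D\in A}N_Dq^D\Big)=\prod_{D\in A}P_{g(D)}\big(q^D\big)^{n_D}.
\end{equation}
Equivalently,
\begin{equation}\label{emain2}
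N_D=\sum_{\substack{d\ge1,\ D'\in A\\ dD'=D}}a_d\big(g(D')\big)\,n_{D'} .
\end{equation}
The integers $n_D$ are independent of $J$ and invariant under symplectic deformation. They vanish unless $D^2\ge KD$.
\end{theorem}

{\bf Proof.} Fix a simple curve $v:C\to\Sig$ of index zero, and let $Y,Z\in\Cov(C)$. The group $\Aut_CY$ acts on $\Hom_C(Y,Z)$. Its orbits are the isomorphism classes of coverings of $Z$ that are isomorphic to $Y$ over $C$, and the stabilizers are the deck groups over $Z$. By (\ref{emed}) applied to $Z$,
$$\sum_{Y\in\Cov(C)}\frac{|\Hom_C(Y,Z)|}{|\Aut_CY|}\,t^{\deg Y}=\log P_{g(Z)}\big(t^{\deg Z}\big).$$
Multiplying by $w(Z)$, summing over $Z$, and using (\ref{ew}), we get
\begin{equation}\label{eloc}
\sum_{Y\in\Cov(C)}\frac{\eps(Y)}{|\Aut_CY|}\,t^{\deg Y}=\sum_{Z\in\Cov(C)}w(Z)\log P_{g(Z)}\big(t^{\deg Z}\big).
\end{equation}
Put $t=q^{v_*[C]}$ and sum over all $v$. By Proposition \ref{p1} and (\ref{eN}), the left-hand side becomes $\sum N_Dq^D$. A covering $Z$ of class $D$ has genus $g(D)$, so the right-hand side becomes $\sum n_D\log P_{g(D)}(q^D)$. This proves (\ref{emain}) and (\ref{emain2}).

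A class of positive area is not torsion, so the sum in (\ref{emain2}) is finite. Since $a_1(g)=1$, this formula determines the $n_D$ from the $N_D$ by induction on divisibility. Their invariance follows.

Finally, let $n_D\ne0$. Then $D=dD'$, where $D'$ is the class of a simple curve $C$ of index zero. The adjunction inequality gives
$$D'^2+KD'\ge2g(C)-2=2KD',$$
that is, $D'^2\ge KD'$. This settles the case $d=1$. If $d>1$, then $C$ has a nontrivial unbranched covering, so $KD'=g(C)-1\ge0$. Hence $D^2\ge d^2KD'\ge KD$. \proofend

\begin{corollary}\label{c1}
(1) The series of disconnected invariants $\exp\big(\sum_{KD\ge0}N_Dq^D\big)$ has integer coefficients.

(2) Suppose that $H_2(\Sig,\Z)$ is torsion free, and let $D\in A$ be primitive with $KD\ge0$. Then the numbers $c_d=dN_{dD}$ are integers, and for every prime $p$ and all $m,k\ge1$,
$$c_{mp^k}\equiv c_{mp^{k-1}}\pmod{p^k}.$$
\end{corollary}

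{\bf Proof.} The classes with $KD=-1$ contribute the same factors $\exp(n_Dq^D)$ to both sides of (\ref{emain}). All other factors on the right have integer coefficients, which gives (1).

Restricting (\ref{emain2}) to the multiples of $D$, we similarly get $\exp(\sum_dc_dt^d/d)\in1+t\Z[[t]]$. Write this series as $\prod_e(1-t^e)^{-b_e}$ with $b_e\in\Z$. Then $c_d=\sum_{e|d}eb_e$, which gives (2). \proofend

\section{Counting curves on $\PP^2_r$}\label{sec3}

Let $\PP^2_r$ now be the plane blown up at $r$ very general points, with its complex structure, and let $\M_D$ be the space of algebraic stable maps. The algebraic and symplectic invariants agree \cite{LT}, so Theorem \ref{t1} converts the invariants computed in \cite{Pa} into integers $n_D$. Consider \emph{Segre's inequality}:
\begin{enumerate}
\item[(S)] for every $r$, each irreducible curve $C\subset\PP^2_r$ of geometric genus $g$ satisfies $KC\le g-1$.
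\end{enumerate}
It is known for $g=0$ \cite{GP}. By the genus formula it gives $C^2\ge p_a(C)-1$. So it implies the open conjecture that every curve of negative self-intersection on $\PP^2_r$ is a $(-1)$-curve. Nagata's conjecture, a weaker consequence, was recently proved in \cite{OA}.

\begin{theorem}\label{t2}
Statement (S) holds if and only if, for all $r$ and all $D\in A$, every element of $\M_D$ has a smooth domain. In that case $\M_D$ is finite, and
$$n_D\ \ge\ \#\{C\in|D|\ :\ C\text{ is irreducible of geometric genus }g(D)\},$$
with equality if $\M_D$ is reduced. In particular, one negative $n_D$ would refute (S).
\end{theorem}

The proof uses a holomorphic counterpart of Propositions \ref{p2} and \ref{p3}.

\begin{lemma}\label{l1}
Let $U$ be a finite-dimensional complex representation of a finite group $G$, and let $\kappa:(U,0)\to(U,0)$ be an equivariant holomorphic germ with an isolated zero. There is a finite $G$-set $S$ such that, for every subgroup $H$, the multiplicity of $\kappa:U^H\to U^H$ at $0$ equals $|S^H|$.
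\end{lemma}

{\bf Proof.} We use induction on the multiplicity $\mu$ of $\kappa$, for all groups at once. If $\mu=1$, then $d\kappa(0)$ is invertible and we take $S$ to be a point.

Let $\mu>1$. For small $t\ne0$, the map $\kappa+t\cdot\mathrm{id}$ has finitely many zeros in a small invariant ball, of total multiplicity $\mu$. The origin is a simple zero, so every zero has multiplicity less than $\mu$. Choose a representative $z$ of each orbit of zeros. By induction, the germ at $z$ yields a finite set $S_z$ with an action of the stabilizer $G_z$. Put $S=\coprod_zG\times_{G_z}S_z$. Then $|S^H|$ is the total multiplicity of the zeros of $(\kappa+t\cdot\mathrm{id})|_{U^H}$, which is the multiplicity of $\kappa|_{U^H}$. \proofend

{\bf Proof of Theorem \ref{t2}.}
{\it Step 1: Degenerate maps.} If (S) holds, all domains are smooth by Proposition \ref{p1}.

Suppose that $C\subset\PP^2_r$ violates (S), and put $k=KC-g+1\ge1$. Then $C$ is not an exceptional divisor, so its image in the plane is a curve. Blow up $2k$ further very general points, and join them in pairs by $k$ lines. The strict transform of each line has canonical degree $-1$ and meets $C$. Attach each of them to the normalization of $C$ at one point. The result is a stable map with a nodal domain, of genus $g$ and of canonical degree $g-1$.

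\smallskip
{\it Step 2: Finiteness.} Assume (S) from now on. If simple curves of index zero formed a family of positive dimension, one of them would pass through a further very general point. Its strict transform would violate (S) on $\PP^2_{r+1}$. So each class contains finitely many such curves, and every $\M_D$ is finite by Proposition \ref{p1}.

A moduli space of the expected dimension has virtual class equal to its fundamental class. Hence (\ref{eN}) holds with $\eps(Y)$ replaced by the length $\mu(Y)$ of the deformation space of $Y\to\Sig$. Define weights $w'$ by (\ref{ew}) with $\mu$ in place of $\eps$. The derivation of (\ref{eloc}) and (\ref{emain2}) applies unchanged. Since (\ref{emain2}) determines the $n_D$, we obtain
$$n_D=\sum_{(v,Y)\in\M_D}w'(Y).$$

\smallskip
{\it Step 3: Positivity.} Let $\tilde C\to C$ be a Galois covering with group $G$ of a simple curve of index zero, and let $u:\tilde C\to\Sig$ be the composite map. Let $U$ and $F$ be the groups $H^0$ and $H^1$ of the normal sheaf $u^*T\Sig/T\tilde C$. The deformation space of $u$ is the zero scheme of an equivariant holomorphic Kuranishi map $\kappa:(U,0)\to(F,0)$. Its zero is isolated by Step 2. As in Step 2 of the proof of Proposition \ref{p2}, the action is free and the index is zero, so $U\simeq F$ as $G$-modules.

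Unbranched coverings extend uniquely over deformations of their base. Hence the deformations of $\tilde C/H\to\Sig$ are the $H$-equivariant deformations of $u$, and they form the zero scheme of $\kappa|_{U^H}$. By Lemma \ref{l1}, there is a finite $G$-set $S$ with $\mu(\tilde C/H)=|S^H|$ for all $H$. By uniqueness of the weights, $w'(\tilde C/I)$ is the number of orbits of $S$ isomorphic to $G/I$.

Thus all weights $w'$ are nonnegative, and $w'(C)=\mu(C)\ge1$. This proves the inequality. If $\mu(Y)=1$, then $\mu(Y)\ge w'(C)+|\Aut_CY|\,w'(Y)$ forces $w'(Y)=0$ when $Y\ne C$, while $w'(Y)=1$ when $Y=C$. This proves the case of equality. \proofend

\begin{example}\label{ex2}
\rm Neither of the following examples depends on (S).

(1) On $\PP^2_9$, the anticanonical cubic has a non-torsion normal bundle of degree zero, and its multiple is the only member of $|-dK|$. All its unbranched coverings are regular and have sign $+1$. Thus $N_{-dK}=\frac1d\sum_{e|d}e$, whereas $n_{-K}=1$ and $n_{-dK}=0$ for $d>1$.

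(2) On $\PP^2_{11}$, let $L$ be the class of a line and $E_i$ the exceptional classes, and take
$$D=6L-2(E_1+\dots+E_8)-E_9-E_{10}-E_{11}.$$
The system $|-2K_{\PP^2_8}|$ is free of dimension three, so $|D|$ consists of one smooth curve of genus two, which is regular. Hence $n_D=N_D=1$. The class $dD$ has $g(dD)=d+1$, and $n_D$ enters $N_{dD}$ with the following coefficient:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||c|c|c|c|}
\hline $d$&1&2&3&4\\
\hline $a_d(2)$&$1$&$15/2$&$220/3$&$5275/4$\\
\hline
\end{tabular}
\end{center}
So $N_{2D}-15/2$ and $N_{3D}-220/3$ are integers. By Corollary \ref{c1}(2), $p^kN_{p^kD}\equiv1\pmod p$ for every prime $p$. Hence the invariant $N_{p^kD}$, of genus $p^k+1$, has denominator exactly $p^k$.
\end{example}

\end{document}
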